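\documentclass[11pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{microtype}
\usepackage[hidelinks]{hyperref}
\numberwithin{equation}{section}
\allowdisplaybreaks[1]
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\E}{\mathbb E}
\newcommand{\ii}{\mathrm i}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\op}{\mathrm{op}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Optimal restricted isometry for Fourier matrices]{Optimal Restricted Isometry for Sampled Fourier Matrices via Rigidity}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\begin{abstract}
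We prove that $C_\varepsilon r\log n$ random rows of the $n\times n$ discrete Fourier matrix have, with high probability, the restricted isometry property of order $r$ with constant $\varepsilon$. There is no restriction on $r$ or on the arithmetic of $n$. This is the order conjectured in the work of Rudelson and Vershynin, and it is optimal for independent draws. The best earlier count, due to Burstein, Iosevich, and Krause, is $r\log\frac{2en}{r}\log(2r)$, which cannot be improved for Walsh matrices. Our estimate holds for all functions with squared Fourier ratio at most $r$, and also for trigonometric polynomials with any $n$ prescribed frequencies in $\mathbb Z^d$, with constants independent of $d$.

The proof studies the sample points on which an extremal polynomial is large. Moving these points along a random arithmetic progression shows that they are unlikely to occur in the sample unless they have many infinitesimal symmetries, and many symmetries allow the extremal polynomial to be improved. This gives the upper energy estimate, from which an information-theoretic argument derives the two-sided one.
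\end{abstract}
\maketitle

\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper determines, up to a constant factor, how many random values of a function on $\mathbb Z_n$ are needed to measure its energy, when the same points must serve for every function with a concentrated spectrum. In matrix language this is the restricted isometry problem for the discrete Fourier transform, which goes back to the work of Cand\`es and Tao \cite{CT}.

We write $e(t)=e^{2\pi\ii t}$ and $\widehat f(\xi)=n^{-1/2}\sum_{x\in\mathbb Z_n}f(x)e(-x\xi/n)$, and take norms with respect to counting measure. Following \cite{BIK}, we measure concentration by the Fourier ratio $\|\widehat f\|_1/\|\widehat f\|_2$, and consider the class
\begin{equation}\label{eq:class}
 \mathcal F_r:=\{f:\mathbb Z_n\to\mathbb C:\ \|\widehat f\|_1^2\le r\|f\|_2^2\},\qquad 1\le r\le n.
\end{equation}
It contains every function with at most $r$ nonzero Fourier coefficients. A matrix $B$ has the \emph{restricted isometry property} (RIP) of order $r$ with constant $\varepsilon$ if $\bigl|\|By\|_2^2-\|y\|_2^2\bigr|\le\varepsilon\|y\|_2^2$ for all $r$-sparse $y$. An energy estimate on \eqref{eq:class} therefore contains RIP for the sampled rows of the Fourier matrix.

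\subsection{The restricted isometry problem for Fourier matrices}

At fixed distortion, Cand\`es and Tao \cite{CT} showed that $O(r\log^6n)$ random rows suffice. The count was lowered by Rudelson--Vershynin \cite{RV}, Cheraghchi--Guruswami--Velingker \cite{CGV}, Bourgain \cite{Bourgain}, and Haviv--Regev \cite{HR}, who reached $r\log^2r\log n$. Burstein--Iosevich--Krause \cite{BIK} recently obtained
\begin{equation}\label{eq:old}
 r\log\frac{2en}{r}\log(2r).
\end{equation}
All of these proofs apply to every unitary matrix with entries of equal modulus. In that generality \eqref{eq:old} is sharp, since B\l asiok--Lopatto--Luh--Marcinek--Rao \cite{BLLMR} proved a matching lower bound for Walsh matrices. For the cyclic group the known lower bound is $r\log n$ \cite{BLM}, and this has long been conjectured to be the true order; see \cite{RV}, the introduction of \cite{BLLMR}, and \cite[Open Problem 6.1]{Bandeira}. Our main theorem proves the conjecture.

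\begin{theorem}[Optimal uniform sampling on cyclic groups]\label{thm:main}
There are absolute constants $C,c>0$ with the following property. Let $n\ge2$, $1\le r\le n$, $0<\varepsilon<1$, and
\begin{equation}\label{eq:count}
 m\ge C\varepsilon^{-4}\log\frac2\varepsilon\cdot r\log n.
\end{equation}
Let $S$ consist of $m$ independent uniform points of $\mathbb Z_n$, counted with multiplicity. Then, with probability at least $1-3\exp(-c\varepsilon^2m/r)$,
\begin{equation}\label{eq:energy}
 (1-\varepsilon)\|f\|_2^2\le\frac nm\sum_{x\in S}|f(x)|^2\le(1+\varepsilon)\|f\|_2^2
 \qquad\text{for every }f\in\mathcal F_r.
\end{equation}
If $m\le n$, the same holds for a uniform $m$-element subset and for Bernoulli sampling with parameter $m/n$.
\end{theorem}

When $r$ is a fixed power of $n$, the count \eqref{eq:count} is smaller than \eqref{eq:old} by a factor of order $\log n$. In particular, the Fourier and Walsh matrices have different thresholds. The usual consequence for recovery is as follows.

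\begin{corollary}[Uniform sparse recovery]\label{cor:recovery}
Let $3s\le n$ and $m\ge Cs\log n$, choose $S$ as in Theorem~\ref{thm:main}, and put $B=m^{-1/2}(e(x\xi/n))_{x\in S,\,\xi\in\mathbb Z_n}$. With probability at least $1-3e^{-cm/s}$ the following holds for all $y\in\mathbb C^n$, all $\nu\ge0$, and all data $b$ with $\|By-b\|_2\le\nu$. Every minimizer $y^\sharp$ of $\|v\|_1$ subject to $\|Bv-b\|_2\le\nu$ satisfies
\[
 \|y^\sharp-y\|_2\le C\Bigl(s^{-1/2}\min_{|\supp v|\le s}\|y-v\|_1+\nu\Bigr).
\]
\end{corollary}

\subsection{Arbitrary frequency sets and the upper estimate}

The proof takes place on a torus, where the position of the frequencies is irrelevant. Let $\Gamma\subset\mathbb Z^d$ have at most $n$ elements, where $n\ge2$, and let $x_1,x_2,\ldots$ be independent uniform points of $\mathbb T^d=\mathbb R^d/\mathbb Z^d$. For $r>0$ put
\begin{equation}\label{eq:Kr}
 \mathcal K_r:=\Bigl\{f(x)=\sum_{\xi\in\Gamma}c_\xi e(\xi\cdot x):\ \|c\|_2\le1,\ \|c\|_1\le\sqrt r\Bigr\}.
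\end{equation}

\begin{theorem}[Sampling on the torus]\label{thm:torus}
With an absolute constant $C$, for all $m\ge1$ and $r>0$,
\begin{equation}\label{eq:upper}
 \E\sup_{f\in\mathcal K_r}\sum_{i=1}^m|f(x_i)|^2\le C(m+r\log n).
\end{equation}
If $r\ge1$, $0<\varepsilon<1$, and \eqref{eq:count} holds, then with probability at least $1-\exp(-c\varepsilon^2m/r)$,
\begin{equation}\label{eq:torus}
 \sup_{f\in\mathcal K_r}\Bigl|\frac1m\sum_{i=1}^m|f(x_i)|^2-\int_{\mathbb T^d}|f|^2\Bigr|\le\varepsilon.
\end{equation}
\end{theorem}

In the terminology of \cite{DT,DKT}, this says that $O(r\log n)$ random points give universal discretization of the $L^2$ norm for the $r$-term polynomials from any trigonometric dictionary of size $n$. Most of the work goes into \eqref{eq:upper}.

\subsection{Rigidity and the role of the group}

By duality, a failure of \eqref{eq:upper} is witnessed by weights $u_i$ on some $t$ sample points whose exponential sum $\sum_i\overline{u_i}e(\xi\cdot x_i)$ is large at too many frequencies. We count such frequencies with a smooth convex function $\Phi(u)$, and take $u$ to be extremal. A real vector $\delta$ acts by rotating the $i$th term of the sum at speed $\delta_i$. We call $\delta$ an infinitesimal symmetry if, roughly, this rotation preserves the gradient and Hessian of $\Phi$ to first order. Such vectors are analytic substitutes for Freiman homomorphisms, and the dimension $N$ of the space they form is called the \emph{defect}. It plays the part that Freiman dimension plays in Green's count of sets with small sumset \cite{Green}.

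The first half of the argument shows that witnesses of small defect are too rare to occur in the sample. We move $x_i$ to $x_i+j_ia$, with $j_i\in\mathbb Z$ and $a$ random, and look only at frequencies for which $\xi\cdot a$ is close to zero, as one does in sparse Fourier algorithms \cite{HIKP}. On these frequencies the motion is a small rotation, so two nearby witnesses must differ by an approximate symmetry. Locating a witness twice as accurately then costs about $N$ bits instead of $t$. This is the step that fails for Walsh matrices, where $ja$ takes only two values and there are no small rotations.

The second half shows that a large defect forces the Hessian of $\Phi$ to be large on a vector supported on $O(t/N)$ points. Our extremal problem gives a discount to concentrated weights, so moving mass to this vector improves $u$, which is a contradiction. These two steps prove \eqref{eq:upper}, in dual form, with a polylogarithmic loss in front of $m$. The loss comes from weights spread over many dyadic sizes, and we remove it by a descending induction.

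Finally, a general proposition turns upper estimates into two-sided ones. It uses the predictor and correction records of \cite{BIK}. There each correction is located among all sampled rows, which costs the factor $\log(2r)$ in \eqref{eq:old}. We first use the upper estimate to confine the corrections to a small set, by a planting argument in the spirit of \cite{PP,MNSZ}.

\subsection{Organization and notation}

The deterministic part of the argument is in \S\ref{sec:det}, and the three probabilistic estimates are in \S\ref{sec:prob}. The sampling theorems are proved in \S\ref{sec:proof}, and \S\ref{sec:comp} treats recovery and optimality.

We write $X\lesssim Y$ for $X\le CY$, where $C,c$ denote absolute constants that may vary. We may enlarge $n$, and so assume that it exceeds any given absolute constant. Put
\begin{equation}\label{eq:notation}
 \ell:=\log n,\qquad D:=C_*\ell,\qquad \bar m:=m/\ell .
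\end{equation}
The constant $C_*\ge3$ is fixed in \S\ref{subsec:small}, and no constant in \S\S\ref{sec:det}--\ref{sec:prob} depends on it. Replacing $\Gamma$ by $\Gamma\times\{1\}$ multiplies each polynomial by a unimodular function of a new variable. We therefore assume that every frequency has last coordinate one, so that
\begin{equation}\label{eq:pairwise}
 \text{for uniform }a\in\mathbb T^d,\text{ the variables }\xi\cdot a\ (\xi\in\Gamma)\text{ are uniform and pairwise independent.}
\end{equation}
We regard $\mathbb C^t$ as a real Euclidean space with $\ip uv=\operatorname{Re}\sum\overline{u_i}v_i$. Tensor products are real, products of vectors are coordinatewise, and unmarked norms are Euclidean or Hilbert--Schmidt.

\section{Extremal weights and infinitesimal symmetries}\label{sec:det}

For a tuple $x=(x_1,\ldots,x_t)$ and $u\in\mathbb C^t$, define
\begin{equation}\label{eq:E}
 E_\xi:=D^{-1/2}\bigl(e(\xi\cdot x_i)\bigr)_{i\le t},\qquad K:=\|E_\xi\|^2=\frac tD,\qquad U_\xi:=\ip u{E_\xi}.
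\end{equation}
We likewise write $V_\xi=\ip v{E_\xi}$, $U'_\xi=\ip{u'}{E_\xi}$, and so on. Our goal is to bound
\[
 \Psi_\theta(u):=\sum_{\xi\in\Gamma}(U_\xi-\theta)_+ ,
\]
and we begin by smoothing this function.

\subsection{Smooth thresholds}

For $2\le\theta\le30$, $0<\beta\le1$, and an integer $p\ge40$, the \emph{threshold with parameters} $(\theta,\beta,p)$ is
\begin{equation}\label{eq:psi}
 \psi(U):=\beta\bigl((1+y_+^p)^{1/p}-1\bigr),\qquad y=\frac{U-\theta}\beta,\qquad\text{with width }\sigma:=\frac\beta p .
\end{equation}
It is convex in $U$ and nonincreasing in $p$, it has $0\le\psi'\le1$, and
\begin{equation}\label{eq:sandwich}
 (U-\theta-\beta)_+\le\psi(U)\le(U-\theta)_+.
\end{equation}
Let $w(U):=\max_{1\le k\le4}\sup_{|U'-U|\le\sigma}\sigma^{k-1}|\psi^{(k)}(U')|$. Then
\begin{equation}\label{eq:w}
 \sup_{|U'-U|\le\sigma}w(U')\lesssim\psi'(U)+e^{-p}1_{\{|U-\theta|\le\beta\}}.
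\end{equation}
Indeed, for $y>0$ we have $\psi'=G(p\log y)$, where $G(z)=(1+e^{-z})^{-1+1/p}$ has its first three derivatives bounded by $CG$. Hence $\sigma^{k-1}|\psi^{(k)}|\lesssim y^{1-k}\psi'$. If $y\ge1/10$, a shift of $U$ by at most $2\sigma$ changes $y$ and $\psi'$ by bounded factors. If $y<1/10$, the shifted value of $y$ is at most $3/20$, and we use $\psi'\le y_+^{p-1}$.

The smoothed objective, its gradient, and its Hessian are
\begin{equation}\label{eq:Phi}
 \Phi(u):=\sum_\xi\psi(U_\xi),\qquad g:=\sum_\xi\psi'(U_\xi)E_\xi,\qquad H:=\sum_\xi\psi''(U_\xi)E_\xi\otimes E_\xi .
\end{equation}
Note that $\ip ug=\sum U_\xi\psi'(U_\xi)$ dominates both $\Phi(u)$ and $\sum\psi'(U_\xi)$. We say that $u$ is \emph{controlled by} $R$ if
\begin{equation}\label{eq:controlled}
 \ip ug\le2R\qquad\text{and}\qquad\#\{\xi:U_\xi\ge\theta-\beta\}\le e^pR .
\end{equation}
By \eqref{eq:w}, there is an absolute constant $C_0\ge\sup w$ such that \eqref{eq:controlled} implies
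\begin{equation}\label{eq:weights}
 \sum_\xi(1+|U_\xi|)\sup_{|U'-U_\xi|\le\sigma}w(U')\le C_0R .
\end{equation}

\subsection{Regular tuples and their defect}

In the next definition $R$ represents the number of large frequencies, and $M$ collects the losses that the counting argument can afford.

\begin{definition}[Regularity and defect]\label{def:regular}
A \emph{datum} $(u,\psi,R,M)$ consists of $u\in\mathbb C^t$, a threshold $\psi$, and numbers $0<R\le n^5$ and $M\ge2$, such that
\[
 K\ge1,\qquad\|u\|\le2,\qquad\min_i|u_i|\ge\frac1{M\sqrt t},\qquad\sigma\ge\frac1M .
\]
A tuple $x$ is \emph{regular} for this datum if
\begin{equation}\label{eq:regular}
 \sum_\xi w(U_\xi)\le C_0R,\qquad
 \Bigl\|\sum_\xi c_\xi E_\xi\Bigr\|\le M\bigl(\|c\|_1+R\|c\|_\infty\bigr)\quad\text{for all }c\in\mathbb R^\Gamma .
\end{equation}
Put $F(U,z):=R^{-1}\bigl(\psi'(U)z,\ K^{-1/2}\psi''(U)z\otimes z\bigr)$, and for $\delta\in\mathbb R^t$ let
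\[
 L\delta:=\frac d{ds}\Big|_{s=0}\sum_\xi F\bigl(\ip u{e^{\ii s\delta}E_\xi},\,e^{\ii s\delta}E_\xi\bigr).
\]
The \emph{defect} of $x$ is the largest dimension of a subspace of $\mathbb R^t$ on which $\|L\delta\|\le\|u\delta\|/M$.
\end{definition}

Let $J_\delta$ denote multiplication by $\ii\delta$, which is an antisymmetric operator. The two components of $L$ are given by
\begin{align}
 R\,L_1\delta&=J_\delta g-HJ_\delta u,\label{eq:L1}\\
 R\sqrt K\,L_2\delta&=[J_\delta,H]-\sum_\xi\psi'''(U_\xi)\ip{J_\delta u}{E_\xi}\,E_\xi\otimes E_\xi .\label{eq:L2}
\end{align}
For a regular tuple, $\tr H\le C_0RK/\sigma$, and each of the $t$ complex coordinates contributes equally to this trace. The first component of $L$ already bounds the defect.

\begin{lemma}[A trace bound]\label{lem:trace}
Let $x$ be regular with defect $N$, and let $\lambda\ge2R/M$. If $\ip{u_i}{g_i}\ge\lambda|u_i|^2$ for all but at most $K$ indices, then $N\le K+2C_0RK/(\lambda\sigma)$.
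\end{lemma}
\begin{proof}
Take $\delta$ in the subspace defining the defect, vanishing at the exceptional indices, and put $z=J_\delta u$. Pairing \eqref{eq:L1} with $z$ gives
\begin{equation}\label{eq:first-order}
 \ip z{Hz}\ge\sum_i\delta_i^2\ip{u_i}{g_i}-\frac RM\|z\|^2 .
\end{equation}
Thus $H\ge\lambda/2$ on a subspace of dimension at least $N-K$, and we compare with the trace.
\end{proof}

When the defect is not far below this bound, the second component of $L$ forces $H$ to be large on a vector with small support. The following lemma loses almost nothing in the size of the quadratic form, and its bound on the support does not involve the auxiliary parameter $\kappa$. Both features will be needed.

\begin{lemma}[Symmetries produce a sparse vector]\label{lem:cell}
Let $0<\kappa\le c$, and let $x$ be regular with defect $N$. Suppose that
\[
 K,M\ge\kappa^{-50},\qquad N\ge\max\{8K,\kappa K/\sigma\},\qquad\min_i|u_i|\ge\kappa t^{-1/2},\qquad\lambda\ge\kappa R .
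\]
Let $T_1=\{i:|u_i|\le\kappa^{-3}t^{-1/2}\}$, with complement $T_0$. Suppose that, with at most $K$ exceptions, $\ip{u_i}{g_i}\ge\lambda|u_i|^2$ on $T_1$ and $\ip{u_i}{g_i}\ge\kappa\lambda|u_i|^2$ on $T_0$. Then there is a unit vector $v$, supported on at most $Ct/N$ indices of $T_1$, such that
\[
 \ip v{Hv}\ge(1-5\kappa)\lambda .
\]
\end{lemma}
\begin{proof}
Let $B=H/\lambda$, and let $B_0,B_1$ be its compressions to the coordinates in $T_0,T_1$. Since $|T_0|\le4\kappa^6t$,
\[
 \tr B\le C_0\kappa^{-2}N,\qquad\tr B_0\le4C_0\kappa^4N .
\]
Let $\phi$ vanish below $1-3\kappa$, equal one above $1-2\kappa$, and be linear in between. Put $A=\phi(B_1)$, extended by zero. We view $A$ as a matrix of real $2\times2$ blocks $A_{ij}$, and set $d_j^2=\sum_i\|A_{ij}\|^2$.

We first pass to a subspace of symmetries that $A$ detects. For $\delta$ in the subspace defining the defect, write $z=J_\delta u=z_0+z_1$ according to $T_0,T_1$. We require that
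\begin{itemize}
\item $\delta$ vanishes at the exceptional indices;
\item $z_0$ is orthogonal to the eigenvectors of $B_0$ with eigenvalue above $\kappa^2/4$;
\item $z_1$ is orthogonal to the eigenvectors of $B_1$ with eigenvalue above $\kappa^{-3}$;
\item $\|Az\|^2\le(8t/N)\sum_jd_j^2|z_j|^2$.
\end{itemize}
Each requirement holds on a subspace of codimension at most $N/8$. For the last one, note that dividing each nonzero block column of $A$ by $d_j$ gives a matrix of squared Hilbert--Schmidt norm at most $t$. We are left with a subspace $\mathcal D$ of dimension $N'\in[N/2,N]$.

On $\mathcal D$, \eqref{eq:first-order} and positivity of $B$ give
\[
 \|z_1\|^2+\kappa\|z_0\|^2-\tfrac\kappa4\|z\|^2\le\ip z{Bz}\le(1+\kappa)\ip{z_1}{Bz_1}+\tfrac\kappa2\|z_0\|^2 .
\]
Hence
\[
 (1-2\kappa)\|z_1\|^2+\tfrac\kappa8\|z\|^2\le\ip{z_1}{Bz_1}\le(1-2\kappa)\|z_1\|^2+\kappa^{-3}\|Az\|^2 .
\]
Together with the last requirement and the definition of $T_1$, this yields
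\begin{equation}\label{eq:detect}
 \sum_jd_j^2\delta_j^2\ge\kappa^{11}N\|u\delta\|^2\qquad(\delta\in\mathcal D).
\end{equation}

Next we show that $A$ nearly commutes with these symmetries. Let $(\delta^k)$ be a basis of $\mathcal D$ which is orthonormal for the norm $\|u\delta\|$, and put $J_k=J_{\delta^k}$ and $X=\sum_k\|[J_k,A]\|^2$. Since $\phi$ is nondecreasing and $\kappa^{-1}$-Lipschitz, comparing entries in an eigenbasis of $B_1$ gives $\kappa\|[J_k,A]\|^2\le\ip{[J_k,B]}{[J_k,A]}$. We substitute \eqref{eq:L2} and use the identity $\ip E{[J,A]E}=-2\ip{JE}{AE}$. With $\delta^\xi:=\sum_k\ip{J_ku}{E_\xi}\delta^k$, the result is
\[
 \kappa\lambda X\le\frac{R\sqrt K}M\sqrt{NX}+2\sum_\xi|\psi'''(U_\xi)|\,\|\delta^\xi E_\xi\|\,\|E_\xi\| .
\]
Bessel's inequality gives $\|u\delta^\xi\|\le\sqrt K$, so $\|\delta^\xi E_\xi\|\le K/\kappa$. The last term is therefore at most $2C_0RK^{3/2}/(\kappa\sigma^2)\le2C_0RN^2\kappa^{-3}K^{-1/2}$. It follows that
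\begin{equation}\label{eq:commutator}
 X\le CN^2\bigl(\kappa^{-4}M^{-2}+\kappa^{-5}K^{-1/2}\bigr)\le\kappa^{15}N^2 .
\end{equation}

Now change to a basis of $\mathcal D$ which is orthonormal for the form $\sum d_j^2\delta_j^2$, and let $a_j\in\mathbb R^{N'}$ list the $j$th coordinates of its elements. Thus $\sum_jd_j^2\,a_j\otimes a_j=I$. By \eqref{eq:detect} and \eqref{eq:commutator}, the sum of the squared commutators in the new basis is at most $\kappa^4N$. The block $(i,j)$ contributes at least $(|a_i|^2+|a_j|^2-2|a_i\cdot a_j|)\|A_{ij}\|^2$ to that sum, because multiplication by $\ii$ is an isometry. Therefore
\begin{equation}\label{eq:local}
 \sum_{i,j}\|A_{ij}\|^2\min_\pm|a_i\pm a_j|^2\le\kappa^4N .
\end{equation}

Choose $j$ at random with probability $d_j^2|a_j|^2/N'$, and let $\mathcal C_j=\{i\in T_1:\min_\pm|a_i\pm a_j|\le|a_j|/2\}$. If $i\in\mathcal C_j$, then $a_i\ne0$ and $|a_j|^2\le\frac43(a_j\cdot a_i)^2/|a_i|^2$. Summing first over $j$, and then using \eqref{eq:local}, we find
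\[
 \E|\mathcal C_j|\le\frac{4t}{3N'},\qquad\E\,d_j^{-2}\sum_{i\notin\mathcal C_j}\|A_{ij}\|^2\le8\kappa^4 .
\]
So there are $j$ with $|\mathcal C_j|\le Ct/N$ and a nonzero real column $v^0$ of $A$ whose restriction $v$ to $\mathcal C_j$ satisfies $\|v-v^0\|\le\kappa\|v^0\|$. The vector $v^0$ lies in the spectral subspace where $B_1\ge1-3\kappa$. Hence $\ip v{Bv}\ge(1-3\kappa)(1-\kappa)^2\|v\|^2$, and we normalize $v$.
\end{proof}

\subsection{Maximizers and the exchange of mass}

We now set up extremal problems whose solutions cannot admit such a sparse vector. For $0\le\alpha\le10^5$, $y>0$, and $\tau\ge0$, define the penalty
\begin{equation}\label{eq:penalty}
 \mathcal P(u):=\sum_i\bigl(|u_i|^2+\alpha\min\{|u_i|^2,y\}+\tau1_{\{u_i\ne0\}}\bigr).
\end{equation}
Its sublevel sets are compact. Given $u$, call $i$ \emph{light} if $|u_i|^2\le y$. Let $\omega_i=1+\alpha$ for light indices and $\omega_i=1$ otherwise, and put $\|z\|_\omega^2=\sum\omega_i|z_i|^2$. Concavity gives
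\begin{equation}\label{eq:concave}
 \mathcal P(u')-\mathcal P(u)\le\|u'\|_\omega^2-\|u\|_\omega^2\qquad(\supp u'\subseteq\supp u).
\end{equation}
Suppose that $\Phi(u)>0$ and that $u$ maximizes $\Phi$ among vectors supported in $\supp u$ with $\mathcal P\le\varrho$. Then $\mathcal P(u)=\varrho$, and Lagrange multipliers on the ellipsoid given by \eqref{eq:concave} show that
\begin{equation}\label{eq:lagrange}
 g_i=\lambda_0\omega_iu_i\quad(i\in\supp u),\qquad\text{where }R:=\ip ug,\quad\lambda_0:=R/\|u\|_\omega^2 .
\end{equation}
Thus mass on light indices earns at the rate $(1+\alpha)\lambda_0$, while concentrated mass costs only $\lambda_0$.

\begin{lemma}[Exchange]\label{lem:exchange}
Let $R,\lambda_0$ be as in \eqref{eq:lagrange}, with $R/2\le\lambda_0\le10^6R$, and let $u$ be controlled by $R$. Let $0<\kappa\le1\le S$ and $\tau\le y\le c(\kappa/S)^5/D$. Suppose that a unit vector $v$, supported on at most $SD\sigma$ light indices, satisfies $\ip v{Hv}\ge(1+\kappa)\lambda_0$. Then some $u'$ supported in $\supp u\cup\supp v$ has
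\[
 \mathcal P(u')\le\mathcal P(u),\qquad\Phi(u')\ge\Phi(u)+c(\kappa/S)^4\sigma R .
\]
\end{lemma}
\begin{proof}
Let $\zeta^2=c_1(\kappa/S)^3\sigma$ with $c_1$ small, let $b=(1+\kappa/2)\lambda_0\zeta^2/(2R)$, and put $u^\pm=(1-b)u\pm\zeta v$. By \eqref{eq:concave}, the factor $1-b$ lowers the penalty by at least $(1+\kappa/4)\zeta^2$. With $s=|\supp v|$, adding $\pm\zeta v$ raises it by at most $(\zeta+\sqrt{sy})^2+(1+\alpha)sy\le(1+\kappa/4)\zeta^2$. Hence $\mathcal P(u^\pm)\le\mathcal P(u)$.

Convexity gives $\Phi((1-b)u)\ge\Phi(u)-bR$. We also have $V_\xi^2\le s/D\le S\sigma$, and $\psi''(U+\Delta)\ge\psi''(U)-|\Delta|w(U)/\sigma^2$ for every real $\Delta$. Taylor's formula and \eqref{eq:weights} now give
\[
 \frac{\Phi(u^+)+\Phi(u^-)}2\ge\Phi(u)-bR+\frac{\zeta^2}2\Bigl(\ip v{Hv}-\frac{C_0RS}\sigma\bigl(b+\zeta\sqrt{S\sigma}\bigr)\Bigr).
\]
For small $c_1$ the error inside the bracket is at most $\kappa\lambda_0/4$, so the right side is at least $\Phi(u)+\kappa\zeta^2\lambda_0/8$.
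\end{proof}

A union bound requires weights from a finite set. Rounding must preserve \eqref{eq:lagrange} at all but $K=t/D$ indices, and we achieve this by rounding at random.

\begin{lemma}[Rounding]\label{lem:round}
Let $x$ be regular for $(u,\psi,R,M)$, with $M\ge C$ and $\|u\|\le3/2$. Suppose that $u$ is controlled by $R$ and that $g_i=\lambda_iu_i$ with $0\le\lambda_i\le MR$. Put $\eta=M^{-10}t^{-1/2}$. There is $\tilde u\in\eta\,\mathbb Z[\ii]^t$ such that $\|\tilde u-u\|_\infty\le2\eta$, $\max_\xi|\tilde U_\xi-U_\xi|\le M^{-9}$, the tuple $x$ is regular for $(\tilde u,\psi,R,2M)$, and
\[
 \ip{\tilde u_i}{\tilde g_i}\ge(\lambda_i-R/M)|\tilde u_i|^2\qquad\text{for all but at most }K\text{ indices}.
\]
\end{lemma}
\begin{proof}
Round the $2t$ real coordinates one at a time, independently and without bias. By Hoeffding's maximal inequality, with probability at least $3/4$ every intermediate vector changes every $U_\xi$ by at most $M^{-9}\le\sigma$. As long as this holds, \eqref{eq:weights} and \eqref{eq:regular} bound the first and second derivatives of $g$ along a real coordinate by $CM^2R/\sqrt D$ and $CM^3R/D$ respectively. The first-order increments of $g$, stopped at the first violation, form a martingale. So with positive probability there is no violation and
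\[
 \|\tilde g-g\|\lesssim\eta\sqrt t\,M^2R/\sqrt D+\eta^2t\,M^3R/D\lesssim M^{-8}R/\sqrt D .
\]
Then $|\tilde g_i-g_i|\le RM^{-3}t^{-1/2}$ for all but at most $K$ indices, and at these indices $|\tilde g_i-\lambda_i\tilde u_i|\le R|\tilde u_i|/M$. Regularity follows from \eqref{eq:weights}.
\end{proof}

\section{Counting and probability estimates}\label{sec:prob}

We use three standard tools.

\emph{Sudakov's inequality and its dual} \cite[\S3.3]{LT}. A subset of a Euclidean space with Gaussian width $W$ can be partitioned into at most $\exp(CW^2/\eta^2)$ sets of diameter at most $\eta$. Given $n$ linear functionals of norm at most one on a Hilbert space, its unit ball can be partitioned into at most $\exp(C\ell/\eta^2)$ sets on which each functional oscillates by at most $\eta$. We recall that the absolutely convex hull of $2n$ unit vectors has width $O(\sqrt\ell)$, and that the image of the unit ball under an operator has width at most its Hilbert--Schmidt norm.

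\emph{Concentration} \cite[Theorems 6.12 and 12.5]{BLMbook}. Let $\phi$ range over a separable class with $0\le\phi\le b$, let $x_1,\ldots,x_m$ be independent and identically distributed, and let $s>0$. Put $Z=\sup_\phi\sum_i\phi(x_i)$ and $Z_0=\sup_\phi|\sum_i(\phi(x_i)-\E\phi)|$. Each of the inequalities
\begin{equation}\label{eq:conc}
 Z\le2\E Z+Cbs,\qquad Z\ge\tfrac12\E Z-Cbs,\qquad Z_0\le2\E Z_0+C\bigl(sm\sup\nolimits_\phi\E\phi^2\bigr)^{1/2}+Cbs
\end{equation}
fails with probability at most $e^{-s}$.

\emph{Rudelson's inequality} \cite{Rudelson}. For bounded, independent, identically distributed vectors $a_1,\ldots,a_m$ in a real or complex Hilbert space,
\begin{equation}\label{eq:rudelson}
 \E\Bigl\|\sum_ia_ia_i^*\Bigr\|_\op\lesssim m\|\E a_1a_1^*\|_\op+\log(2m)\,\E\max_i\|a_i\|^2 .
\end{equation}

\subsection{The measure of tuples with small defect}

A sample of size $m$ has at most $(em/t)^t\le(\bar m/K)^t$ subsets of size $t$. The next proposition therefore excludes tuples of small defect as soon as $R$ is sufficiently larger than $\bar m$.

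\begin{proposition}[Rigid tuples are rare]\label{prop:count}
Fix a datum $(u,\psi,R,M)$ and $N\ge0$, and let $X\subseteq(\mathbb T^d)^t$ be the set of regular tuples with defect at most $N$.
\begin{enumerate}
\item The Haar measure of $X$ is at most $M^{Ct}(K/R)^te^{CN\ell}$.
\item Fix a set $T'$ of at least $t/2$ indices and a second datum $(u',\tilde\psi,R',M)$ on $T'$. There is an absolute $c_0>0$ such that the set of $x\in X$ whose restriction to $T'$ is regular for the second datum, with defect at most $c_0|T'|$, has measure at most
\[
 M^{Ct}(K/R)^{3t/4}(K/R')^{t/4}e^{CN\ell}.
\]
\end{enumerate}
\end{proposition}

\begin{proof}
Let $Q$ be the largest power of two not exceeding $\max\{1,R/K\}$. For $a\in\mathbb T^d$ and $j\in\mathbb Z^t$, write $x+ja=(x_i+j_ia)_i$. Below we define when a direction $a$ is \emph{generic} for $x\in X$, in such a way that the generic directions have measure at least $3/4$. We then prove the following.

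\smallskip\noindent\emph{Claim.} Fix $x^0$ and $a$, and let $\mathcal J$ be the set of $j\in\mathbb Z^t$ such that $x^0+ja\in X$ and $a$ is generic for $x^0+ja$. For powers of two $1\le Q_2\le Q_1\le Q$, each dyadic cube of side $Q_1$ contains at most $M^{Ct}(Q_1/Q_2)^{CN}$ dyadic cubes of side $Q_2$ that meet $\mathcal J$.

\smallskip
The claim implies the proposition. If $x^0$ and $a$ are independent and uniform, then so are $x^0+ja$ and $a$ for each $j$. Averaging over $j$ in a cube of side $Q$ bounds the measure of $X$ by $M^{Ct}Q^{-t+CN}$, which proves (1). For (2), define $Q'$ from the second datum. If $Q'\le Q$, the bound just obtained suffices. Otherwise average over a cube of side $Q'$, using directions that are generic for both data. The claim for the second datum, with $c_0$ small, shows that the relevant $j$ lie in a fraction at most $M^{Ct}(Q/Q')^{t/4}$ of the subcubes of side $Q$. We then apply the claim for the first datum in each of these.

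\smallskip\noindent\emph{Windows and generic directions.} A \emph{scale} is a power of two $\Delta\ge1$ for which $\rho:=(\Delta/Q)^{1/11}\le M^{-C_2}$, where $C_2$ is a large constant. At this scale put
\[
 q:=2\pi\Delta/\rho=2\pi\rho^{10}Q,\qquad\eta:=\rho^{0.9}.
\]
Represent $\xi\cdot a$ in $(-\frac12,\frac12]$, and let $s_\xi$ be $q$ times this representative. For a family $G=(G_\xi)$ of vectors, define
\[
 [G]:=\frac q2\sum_{\xi:\,|s_\xi|\le1}G_\xi,\qquad\mu_k:=\frac12\int_{-1}^1s^k\,ds .
\]
If $G$ does not depend on $a$, then by \eqref{eq:pairwise} the sum $[s^kG]$ has mean $\mu_k\sum G_\xi$ and variance at most $q\sum\|G_\xi\|^2$.

For $x\in X$, let $\partial F$ denote the derivative of $F$ in its first argument, and put
\[
 \bar F:=\sum_\xi F(U_\xi,E_\xi),\qquad\mathcal T:=\sum_\xi\partial F(U_\xi,E_\xi)\otimes E_\xi .
\]
We regard $\mathcal T$ as an operator on $\mathbb C^t$. Applying \eqref{eq:regular} to each fibre of these tensors gives $\|\bar F\|\le M^C$ and $\|\mathcal T\|\le M^C\sqrt K$. Call $a$ generic for $x$ if, at every scale and for every $k\ge0$,
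\begin{equation}\label{eq:generic}
\begin{gathered}
 [w(U)]\le2C_0R,\qquad\bigl\|[s^kF(U,E)]-\mu_k\bar F\bigr\|\le(k+1)\rho^3,\\
 \bigl\|[s^k\partial F(U,E)\otimes E]-\mu_k\mathcal T\bigr\|\le(k+1)\rho^3\sqrt K .
\end{gathered}
\end{equation}
Both $F(U_\xi,E_\xi)$ and $\partial F(U_\xi,E_\xi)$ have norm at most $M^Cw(U_\xi)\sqrt K/R$, and $q\le2\pi\rho^{10}R/K$. By Chebyshev's inequality, \eqref{eq:generic} fails at a given scale with probability at most $M^C\rho^4$. The sum over all scales is at most $1/4$.

\smallskip\noindent\emph{One halving step.} Measure distances in $\mathbb Z^t$ by the norm $\|uj\|$. We show that, at each scale $\Delta$,
\begin{equation}\label{eq:halving}
 \begin{gathered}\text{a subset of }\mathcal J\text{ of diameter at most }\Delta\text{ splits into}\\ \text{at most }C^N\exp(\rho^{0.05}t)\text{ sets of diameter at most }\Delta/2 .\end{gathered}
\end{equation}
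For two tuples $x$ and $x'=x+ja$ from this subset, put $\delta=2\pi j/q$, and mark the quantities belonging to $x'$ with a prime. Then
\begin{equation}\label{eq:motion}
 \|u\delta\|\le\rho,\qquad E'_\xi=e^{\ii s_\xi\delta}E_\xi,\qquad U'_\xi-U_\xi=\sum_{k\ge1}\frac{s_\xi^k}{k!}\ip{(-\ii\delta)^ku}{E_\xi}.
\end{equation}
We partition four times. Each time we fix a reference tuple $x$ in the current class and let $x'$ vary.

First, record the nearest integer to each $\delta_i/\eta$. Since $\|\delta\|^2\le M^2t\rho^2$, these integers form a vector of $\ell^1$ norm at most $4M^2\rho^{0.2}t$, and there are at most $\exp(CM\rho^{0.1}t)$ such vectors. Any two tuples in one class now satisfy $\|\delta\|_\infty\le\eta$.

Second, the sequence $((-\ii\delta)^ku/\sqrt{k!})_{k\ge1}$ has Hilbert norm at most $2\rho$. By \eqref{eq:motion}, for $|s_\xi|\le1$ the difference $U'_\xi-U_\xi$ is a linear functional of this sequence, of norm at most $2\sqrt K$. The dual Sudakov inequality and $K\ell\le t$ give at most $\exp(C\rho^{0.2}t)$ classes, within each of which
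\begin{equation}\label{eq:close}
 |U'_\xi-U_\xi|\le\eta\le\sigma\qquad\text{whenever }|s_\xi|\le1 .
\end{equation}

To prepare the remaining two partitions, let $\mathbf J(z,Z)=(J_\delta z,\ J_\delta Z-ZJ_\delta)$. Then $\|\mathbf J\|_\op\le2\eta$, $L\delta=\mathbf J\bar F-\mathcal T(\ii\delta u)$, and $F(U'_\xi,E_\xi)=e^{-s_\xi\mathbf J}F(U'_\xi,E'_\xi)$. Expand the exponential and apply \eqref{eq:generic} to both $x$ and $x'$. Since $\mu_0=1$, $\mu_1=0$, and $\mu_2=1/3$, we obtain
\begin{align}
 \bar F'-\bar F&=\bigl[F(U',E)-F(U,E)\bigr]+O(M^C\eta^2),\label{eq:even}\\
 -\tfrac13\mathbf J\bar F'&=\bigl[s\bigl(F(U',E)-F(U,E)\bigr)\bigr]+O(M^C\eta^2).\label{eq:odd}
\end{align}

Third, the bracket in \eqref{eq:even} is a combination of the unit vectors $(E_\xi/\sqrt K,0)$ and $(0,E_\xi\otimes E_\xi/K)$, which depend only on $x$. By \eqref{eq:close} and \eqref{eq:generic}, its coefficients have $\ell^1$ norm at most $M^C\eta\sqrt K$. It thus ranges over a set of Gaussian width at most $M^C\eta\sqrt t$. Sudakov's inequality gives at most $\exp(M^C\rho^{0.4}t)$ classes, within each of which $\|\bar F'-\bar F\|\le\rho^{0.7}$.

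Fourth, expand the bracket in \eqref{eq:odd} to first order in $U'-U$. By \eqref{eq:motion} it equals
\[
 \sum_{k\ge1}\frac1{k!}\bigl[s^{k+1}\partial F(U,E)\otimes E\bigr]\bigl((-\ii\delta)^ku\bigr)+\text{remainder}.
\]
The remainder is a combination of the same unit vectors, now with $\ell^1$ norm at most $M^C\eta^2\sqrt K$. For $k\ge2$, the operators depend only on $x$ and $a$, have Hilbert--Schmidt norm at most $(k+2)M^C\sqrt K$, and act on vectors of norm at most $2\eta^k$. For $k=1$, the operator is within $3\rho^3\sqrt K$ of $\mathcal T/3$. The bracket is therefore $-\frac13\mathcal T(\ii\delta u)+\mathcal E$, where $\mathcal E$ ranges over a set of Gaussian width at most $M^C\eta^2\sqrt t$. Consequently
\[
 L\delta=\mathbf J(\bar F-\bar F')-3\mathcal E+O(M^C\eta^2)=-3\mathcal E+O(\rho^{1.6}).
\]
Sudakov's inequality gives at most $\exp(M^C\rho^{0.6}t)$ classes on which $L\delta$ varies by at most $\rho^{1.5}$. With respect to the norm $\|u\delta\|$, the operator $L$ at $x$ has at most $N$ singular values not exceeding $1/M$. The component of $\delta$ orthogonal to the corresponding singular vectors thus varies by at most $M\rho^{1.5}\le\rho/4$. A volumetric partition into at most $C^N$ parts confines the other component to sets of diameter $\rho/4$. This proves \eqref{eq:halving}, if $C_2$ is large enough.

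\smallskip\noindent\emph{Proof of the claim.} The claim is trivial if $Q_1/Q_2\le M^C$. Otherwise split the cube of side $Q_1$ into $M^{Ct}$ subcubes, each of diameter at most a scale $\Delta\le Q_1$. Apply \eqref{eq:halving} until the diameter is at most $Q_2$. The values of $\rho$ decrease geometrically, so the factors $\exp(\rho^{0.05}t)$ have product at most $e^t$. Each resulting set has Euclidean diameter at most $M\sqrt t\,Q_2$, and so meets at most $(CM)^t$ cubes of side $Q_2$.
\end{proof}

\subsection{From upper estimates to two-sided estimates}

The next result uses no group structure. Let $(\phi_\xi)$ be at most $n$ functions bounded by one on a probability space, and let $x_i$ be independent points of that space. Let $\mathcal F$ be a compact class of functions $f=\sum c_\xi\phi_\xi$ with $\|c\|_1^2\le r$ and $\E|f|^2\le1$. Define
\[
 \mathcal V(m):=\E\sup_{f\in\mathcal F}\sum_{i\le m}|f(x_i)|^2,
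\]
which is nondecreasing and subadditive in $m$.

\begin{proposition}[Self-improvement of an upper estimate]\label{prop:twosided}
For integers $1\le m_0\le m$ and $0<\varepsilon\le1$,
\begin{equation}\label{eq:twosided}
 \E\sup_{f\in\mathcal F}\Bigl|\sum_{i\le m}|f(x_i)|^2-m\E|f|^2\Bigr|\le\varepsilon m+C\varepsilon^{-3}\bigl(\mathcal V(m_0)+r\ell\bigr)\log\frac{2m}{\varepsilon m_0}.
\end{equation}
\end{proposition}
\begin{proof}
We may assume that $0\in\mathcal F$. Put
\[
 \eta=c\varepsilon,\qquad q_0=(\eta m_0/m)^5,\qquad\Lambda=\log(1/q_0),\qquad q_1=\eta^3/\Lambda\ge q_0 .
\]
Let $\epsilon_i$ be independent signs. We shall prove
\begin{equation}\label{eq:rademacher}
 \E\sup_f\sum_i\epsilon_i(\operatorname{Re}f(x_i))_+^2\lesssim\eta\,\mathcal V(m)+\eta^{-3}\Lambda\bigl(\mathcal V(m_0)+r\ell\bigr).
\end{equation}
Since $|f|^2=\sum_{k=0}^3(\operatorname{Re}\ii^kf)_+^2$, symmetrization then gives the same bound for the left side of \eqref{eq:twosided}. That side is at least $\mathcal V(m)-m$, so the term $\eta\mathcal V(m)$ can be absorbed.

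Condition on the points, and let $y=(\operatorname{Re}f(x_i))_i$ be a maximizer in \eqref{eq:rademacher}, viewed as a function of the signs. For $k\ge0$ put
\[
 a_k=\sqrt r(1-\eta)^k,\qquad b_k=a_k^2-a_{k+1}^2,\qquad A_k=\{i:y_i>a_k\}.
\]
Then $\sum_kb_k1_{A_k}(i)$ lies between $(1-\eta)^2(y_i)_+^2$ and $(y_i)_+^2$.

\smallskip\noindent\emph{The record.} The vector $y$ is a convex combination of at most $4n$ fixed vectors $v$ with $\|v\|_\infty\le\sqrt{2r}$. As in \cite{BIK}, we maintain a probability distribution on these vectors, initially uniform, and use its mean as a predictor. We visit the pairs $(k,i)$ in lexicographic order and write one bit for each. Let $p_{k,i}$ be the conditional probability that $i\in A_k$, given the bits already written.

If $p_{k,i}\le q_0$, we write a random \emph{signal} $Z_{k,i}$, which equals one with probability $q_1$ when $i\in A_k$ and with probability $q_0$ otherwise.

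If $p_{k,i}>q_0$, we put $i$ in a set $B_k$ and set $Z_{k,i}=0$. The predictor answers yes if its $i$th coordinate exceeds $(a_k+a_{k+1})/2$. It makes a \emph{mistake} if it answers yes and $i\notin A_{k+1}$, or answers no and $i\in A_k$. We write whether a mistake occurred. If so, we reverse the answer and multiply the weight of each $v$ by $\exp(\pm\eta a_kv_i/4r)$, with the plus sign when the corrected answer is yes.

Let $I_k\subseteq B_k$ be the set of corrected yes answers. It is determined by the record through level $k$, and $A_k\cap B_k\subseteq I_k\subseteq A_{k+1}$. Hence
\begin{equation}\label{eq:decomp}
 \sum_i\epsilon_i(y_i)_+^2\le C\eta\|y\|^2+\sum_kb_k|A_k\setminus B_k|+\sum_kb_k\sum_{i\in I_k}\epsilon_i .
\end{equation}
Consider the relative entropy of a distribution with mean $y$ with respect to the current distribution. By Hoeffding's lemma, each mistake at level $k$ lowers it by at least $\eta^2a_k^2/(16r)$. So the numbers $d_k$ of mistakes satisfy
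\begin{equation}\label{eq:mistakes}
 \sum_ka_k^2d_k\le16\eta^{-2}r\log(4n).
\end{equation}

\smallskip\noindent\emph{The last sum in \eqref{eq:decomp}.} Compare the record with a reference record, independent of the signs, in which signals have bias $q_0$ and mistake bits have bias $q_0^2$. We have $\E|B_k|\le\E|A_k|/q_0$. By the chain rule, level $k$ contributes at most
\[
 \kappa_k:=C\Lambda\bigl(q_1\E|A_k|+\E d_k\bigr)
\]
to the relative entropy between the two joint laws of signs and record. Under the reference law, $\exp(\eta\sum_{i\in I_k}\epsilon_i-\eta^2|I_k|/2)$ has mean at most one. The variational formula for relative entropy, used as in \cite{RZ}, gives
\[
 \E\sum_{i\in I_k}\epsilon_i\le\eta\,\E|A_{k+1}|+\eta^{-1}\sum_{k'\le k}\kappa_{k'} .
\]
Multiply by $b_k$ and sum, using $\sum_{k\ge k'}b_k=a_{k'}^2$, $\sum_ka_k^2|A_k|\le\|y\|^2/\eta$, and \eqref{eq:mistakes}. The result is at most $C\eta\E\|y\|^2+C\eta^{-3}\Lambda r\ell$.

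\smallskip\noindent\emph{The middle sum in \eqref{eq:decomp}.} Given the past record, each $Z_{k,i}$ equals one with probability at most $2q_0$. The signals are therefore stochastically dominated by independent selectors $\delta_{k,i}$ of mean $2q_0$. Letting $y'$ range over all vectors $(\operatorname{Re}f(x_i))_i$ with $f\in\mathcal F$, we get
\[
 q_1\E\sum_kb_k|A_k\setminus B_k|=\E\sum_k\sum_{i\in A_k}b_kZ_{k,i}\le\E\sup_{y'}\sum_{i,k}b_k\delta_{k,i}1_{\{y'_i>a_k\}}\le2\,\E\sup_{y'}\sum_i\delta_i(y'_i)_+^2,
\]
where the $\delta_i$ are again independent selectors of mean $2q_0$.

The last inequality is proved one coordinate $i$ at a time. Let $\varphi(y')$ be the contribution of the other coordinates, normalized so that $\sup\varphi=0$, and let $G=\sup(\varphi(y')+2(y'_i)_+^2)$. After replacing the $i$th term by $2\delta_i(y'_i)_+^2$, the expected supremum is $2q_0G$. Before the replacement, any $y'$ with $(y'_i)_+^2>G$ gives a negative value. So the supremum is at most $\sum_{k:\,a_k^2<G}b_k\delta_{k,i}$, whose mean is at most $2q_0G$.

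Finally we average over the points. Since $2q_0m\le m_0$, subadditivity bounds the last expectation above by $2\mathcal V(m_0)$. This proves \eqref{eq:rademacher}.
\end{proof}

\subsection{Gram matrices with a fixed weight}

We also need a counterpart of Lemma~\ref{lem:cell} for a Hessian whose weights are independent of the points. Here it suffices to separate small and large entries, in the manner of Kahn and Szemer\'edi \cite{FKS}.

\begin{lemma}[Localization]\label{lem:gram}
Let $0\le\nu_\xi\le1/R$ with $\sum\nu_\xi\le1$. Put $k(x)=\sum\nu_\xi e(\xi\cdot x)$ and $G=(k(x_i-x_j))_{i,j\le m}$. Suppose that $\ell^{-1/20}\le\gamma\le c$ and $m\le\min\{n^3,\gamma^{10}R\ell\}$. With probability at least $1/2$, some principal submatrix of $G$ of size at most $\gamma^{-5}\ell$ has operator norm at least $\frac12\E\|G\|_\op-C\gamma\ell$.
\end{lemma}
\begin{proof}
Let $B=\{|k|>\gamma\}$ and $k_0=k1_{B^c}$. Since $\int|k|^2\le1/R$, the set $B$ has measure $|B|\le1/(\gamma^2R)$, and $\int_B|k|\le1/(\gamma R)$. Hence all Fourier coefficients of $k_0$ are at most $2/(\gamma R)$ in modulus.

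Let $G_0$ be the off-diagonal part of $(k_0(x_i-x_j))$. Averaging over bipartitions of the indices gives $\E\|G_0\|_\op\le4\E\|(k_0(x_i-x'_j))\|_\op$, where $x'$ is an independent sample. Given $x'$, the rows of the latter matrix are independent, and their second moment is the Gram matrix of the translates $k_0(\cdot-x'_j)$ in $L^2$. Apply \eqref{eq:rudelson} to the rows and then to these translates, bounding the largest row by \eqref{eq:conc}. This gives
\[
 (\E\|G_0\|_\op)^2\lesssim m\Bigl(\frac m{\gamma^2R^2}+\frac\ell R\Bigr)+\ell\Bigl(\frac mR+\gamma^2\ell\Bigr)\lesssim\gamma^2\ell^2 .
\]

Join distinct $i,j$ when $x_i-x_j\in B$. Since $m|B|\le\gamma^8\ell$, all degrees are at most $\ell$ with probability at least $1-1/n$. Call a vertex \emph{high} if its degree is at least $\gamma^2\ell$. By Schur's test, the entries on edges that do not join two high vertices form a matrix of norm at most $2\gamma\ell$.

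Suppose that a connected set of high vertices has more than $\gamma^{-5}\ell$ elements. We choose $L=\lceil4/\gamma^2\rceil$ centres in it successively. Call a vertex \emph{covered} if at least $\gamma^2\ell/2$ of its neighbours are adjacent to centres already chosen. Each chosen centre is covered, and at most $2L\ell/\gamma^2\le\gamma^{-5}\ell$ vertices are ever covered. So after the first step we can take the next centre to be uncovered and adjacent to a covered vertex, and hence within distance three of an earlier centre.

The centres thus lie in a tree with at most $3L$ vertices. Each has $b=\lceil\gamma^2\ell/4\rceil$ further neighbours outside this tree, and these can be taken distinct for distinct centres. A given tree with $v$ edges occurs with probability $|B|^v$, so the expected number of such subgraphs is at most
\[
 m(3L\ell)^{CL}\Bigl(\frac{(m|B|)^b}{b!}\Bigr)^L\le n^4(4e\gamma^6)^\ell\le\frac1n .
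\]

Consequently, with probability at least $3/4$, the matrix $G$ is within $C\gamma\ell$ of a block-diagonal matrix with blocks of size at most $\gamma^{-5}\ell$. One of the corresponding principal submatrices then has norm at least $\|G\|_\op-C\gamma\ell$. Finally, $\|G\|_\op$ is the supremum of $\sum_i|\sum_\xi c_\xi\sqrt{\nu_\xi}\,e(\xi\cdot x_i)|^2$ over unit vectors $c$. By \eqref{eq:conc}, it is at least $\frac12\E\|G\|_\op-C$ with probability at least $3/4$.
\end{proof}

\section{Proof of the sampling theorems}\label{sec:proof}

From now on the vectors $E_\xi$ are formed from the random sample, and a vector supported on $T$ is identified with its restriction to $T$. We have $|U_\xi|\le\|u\|\sqrt m$, so the bounds for $\Psi$ below are trivial unless $m\le n^3$, which we assume when proving them. In each union bound over data, $R$ is first rounded up to a power of two. This preserves regularity and affects only constants.

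\subsection{Weights with small support}\label{subsec:small}

We first combine the counting estimate with the exchange lemma. The result loses a factor that depends only on the size of the support.

\begin{proposition}[A bound with logarithmic loss]\label{prop:small}
If $C_*$ is large enough, then for each $m$ the following holds with probability at least $1-1/n$. For every integer $k\ge0$ and every $u\in\mathbb C^m$ with $\|u\|\le1$ and $|\supp u|\le2^kD$,
\[
 \Psi_{10}(u)\le(k+10)^C\,\bar m .
\]
\end{proposition}
\begin{proof}
Put $\beta_k=(k+10)^{-2}$, $\theta_k=5+10\sum_{0\le j\le k}\beta_j$, and $\varrho_k=1+3\sum_{j>k}\beta_j$, and let $C_1$ be a large constant. Call $k$ \emph{bad} if there are an integer $h\ge C_1\log(1/\beta_k)$ and a vector $u$ with
\begin{equation}\label{eq:bad}
 \|u\|^2\le\varrho_k,\qquad|\supp u|\le2^kD,\qquad\Psi_{\theta_k-h/(10\ell)}(u)\ge e^h\bar m .
\end{equation}
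It suffices to show that no $k$ is bad. The trivial bound on $U_\xi$ forces $h\le2\ell$ in \eqref{eq:bad}, so the level $\theta_k-h/(10\ell)$ lies between $4$ and $7$. In particular $0$ is not bad, since in that case $|U_\xi|\le2$.

Let $k$ be the least bad integer, with corresponding $h$ and support $T^0$. Write $\beta=\beta_k$, $\theta=\theta_k-h/(10\ell)$, and $t_0=2^kD$. Use the penalty \eqref{eq:penalty} with
\[
 \alpha=\beta,\qquad y=\beta^{12}/D,\qquad\tau=\beta/t_0 .
\]
For $T\subseteq T^0$ let $\mathcal B(T)=\{u\in\mathbb C^T:\mathcal P(u)\le\varrho_{k-1}\}$. This set contains every $u\in\mathbb C^T$ with $\|u\|^2\le\varrho_k$.

We record three properties of any maximizer $u$ of a smoothed objective $\Phi$ on $\mathcal B(T)$, when $\Phi(u)>0$ and the first parameter of the threshold is at most $7$. First, \eqref{eq:lagrange} holds with $R/2\le\lambda_0\le2R$. Second, deleting one nonzero coordinate and multiplying by $1+\tau/5$ is feasible. By convexity $0\ge\tau R/5-5R|u_i|^2$, so
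\begin{equation}\label{eq:flat}
 |u_i|^2\ge\frac\beta{25t_0}\qquad(i\in\supp u).
\end{equation}
Third, every unit $v\in\mathbb C^T$ has $\Phi(\pm v)\le R$, so $\sum(|V_\xi|-8)_+\le2R$. By duality, the second condition in \eqref{eq:regular} holds on $T$ with $M=8$.

\smallskip\noindent\emph{The first maximizer.} For $T\subseteq T^0$ let
\[
 p(T)=\max\Bigl\{h,\ \Bigl\lfloor\log\bigl(\bar m^{-1}\max_{\mathcal B(T)}\Psi_{\theta-3\beta}\bigr)\Bigr\rfloor\Bigr\}.
\]
Call $T$ \emph{admissible} if the threshold with parameters $(\theta-\beta,\beta,p(T))$ satisfies $\max_{\mathcal B(T)}\Phi\ge e^h\bar m$. By \eqref{eq:sandwich}, $T^0$ is admissible. Fix a minimal admissible $T$, with $t=|T|$, $p=p(T)$, threshold $\psi$, and maximizer $u$.

Passing to a subset does not increase $p(T)$, and hence does not decrease $\psi$. So $\supp u$ is admissible, and therefore equals $T$. Also $\Psi_{\theta-\beta}(u)\ge e^h\bar m$, so $t>t_0/2$ because $k-1$ is not bad. The number of $\xi$ with $U_\xi\ge\theta-2\beta$ is at most $e^{p+1}\bar m/\beta$. Thus $u$ is controlled by $R=\ip ug\ge e^h\bar m$.

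\smallskip\noindent\emph{The second maximizer.} If $p$ is much larger than $h$, we need a correspondingly larger gain in the count, and it comes from a lower threshold. Put
\[
 \vartheta(q)=\theta-5\beta+\frac\beta q-\frac q{100\ell},
\]
and let $h'$ be the largest integer $q\ge p$ with $\max_{\mathcal B(T)}\Psi_{\vartheta(q)}\ge e^q\bar m$. The integer $p$ qualifies, and $h'\le2\ell$ as before. Set $M=(h'/\beta)^{100}$.

If $h'<2h$, then $R\ge e^{h'/2}\bar m$ and no second maximizer is needed. Suppose that $h'\ge2h$. Define $\beta'$ by
\[
 3\beta'=\vartheta(h')-\vartheta(2h')=\frac\beta{2h'}+\frac{h'}{100\ell}.
\]
Let $u'$ be a maximizer on $\mathcal B(T)$ for the threshold with parameters $(\vartheta(h')-\beta',\beta',3h')$, with support $T'$ and with $R'$ as in \eqref{eq:lagrange}. Then $R'\ge e^{h'}\bar m$. By maximality of $h'$, at most $e^{2h'}\bar m/\beta'$ frequencies have $U'_\xi\ge\vartheta(h')-2\beta'$, so $u'$ is controlled by $R'$. Since $\vartheta(2h')\ge\theta_{k-1}-h'/(10\ell)$ and $k-1$ is not bad, $|T'|>t_0/2\ge t/2$. The width of this threshold is at least $\max\{1/(900\ell),1/M\}$.

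\smallskip\noindent\emph{Counting.} Round $u$, and $u'$ if present, by Lemma~\ref{lem:round}. By Lemma~\ref{lem:trace}, the defect for the rounded $u'$ is at most $C|T'|\ell/D$, which is at most $c_0|T'|$ when $C_*$ is large. Let $N$ be the defect for the rounded vector $\tilde u$.

There are $\ell^{O(1)}$ choices of $k,h,p,h'$ and of the rounded values of $R,R'$. Given these and $t$, there are at most $(\bar m/K)^t$ choices of $T$, and $M^{Ct}$ choices of $T'$ and the rounded vectors. In either case, Proposition~\ref{prop:count} shows that the probability that the sample contains such a configuration with $N\le c_2th'/\ell$ is at most
\[
 M^{Ct}e^{-h't/4}e^{Cc_2h't}\le e^{-h't/8},
\]
provided that $c_2$ is small and $C_1$ is large. Neither choice depends on $C_*$. Since $t\ge D$, these probabilities sum to at most $1/n$. Outside this event,
\begin{equation}\label{eq:Nlarge}
 N\ge c_2th'/\ell\ge c_2C_*Kp .
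\end{equation}

\smallskip\noindent\emph{The contradiction.} Lemma~\ref{lem:trace} gives $N\lesssim Kp/\beta$, so $\beta\lesssim1/C_*$. For large $C_*$, the integer $k$ is therefore large and $K\ge2^{k-1}\ge\beta^{-100}$. By \eqref{eq:flat} and \eqref{eq:Nlarge}, Lemma~\ref{lem:cell} applies to $\tilde u$ with $\kappa=\beta^2$ and $\lambda=(1+\beta)\lambda_0-R/M$; the indices of $T_1$ are light for $u$ because $K$ is large. It gives a unit vector $v$ on at most $Ct/N\le D/p$ light indices.

Since $|V_\xi|\le1$ and $|\tilde U_\xi-U_\xi|\le M^{-9}$, returning from $\tilde u$ to $u$ changes the quadratic form at $v$ by at most $R/M$. Hence $\ip v{Hv}\ge(1+\beta/2)\lambda_0$. Lemma~\ref{lem:exchange}, with $\kappa=\beta/2$ and $S=1/\beta$, contradicts the maximality of $u$.
\end{proof}

We now fix $C_*$, and later constants may depend on it.

\subsection{Removing the logarithmic loss}

Proposition~\ref{prop:small} bounds $\Psi_{10}$ on the whole unit ball by $e^h\bar m$ with $h\lesssim\log\ell$. We shall halve $h$ repeatedly. Each step uses the following consequence of the preceding one. For $s\ge1$, let $\mathcal K_s^\flat\subseteq\mathcal K_s$ be the class of polynomials with $\|c\|_1\le\sqrt s$ and $\|c\|_\infty\le1/\sqrt s$.

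\begin{lemma}[Polynomials with flat coefficients]\label{lem:flat}
Let $A,h\ge1$. Suppose that for every $m$, with probability at least $1/2$, we have $\Psi_A(u)\le Ae^h\bar m$ for all unit $u\in\mathbb C^m$. Then the class $\mathcal K_s^\flat$ satisfies $\mathcal V(m)\le C_A(m+hs\ell)$ for all $m$. Moreover, for each $m$, with probability at least $1-1/n$,
\begin{equation}\label{eq:H}
 \Bigl\|\sum_\xi c_\xi E_\xi\Bigr\|^2\le C_A\bigl(\bar m\|c\|_1\|c\|_\infty+h\|c\|_1^2\bigr)\qquad\text{for all }c .
\end{equation}
\end{lemma}
\begin{proof}
On the event in the hypothesis, duality gives $\|\sum c_\xi E_\xi\|\le4A(\|c\|_1+e^h\bar m\|c\|_\infty)$. For $m_0=\lceil e^{-h}s\ell\rceil$, this and \eqref{eq:conc} imply $\mathcal V(m_0)\le C_As\ell$; if $m_0=1$, the bound is trivial. Proposition~\ref{prop:twosided} then gives $\mathcal V(\lceil hs\ell\rceil)\le C_Ahs\ell$, and subadditivity gives the first assertion. For the second, apply \eqref{eq:conc} for each power of two $s\le2n$. Every nonzero $c$, divided by $(2\|c\|_1\|c\|_\infty)^{1/2}$, belongs to one of these classes.
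\end{proof}

\begin{proposition}[The dual form of the upper estimate]\label{prop:dual}
There is an absolute constant $A$ such that for every $m$, with probability at least $1/2$, we have $\Psi_A(u)\le A\bar m$ for all unit $u\in\mathbb C^m$.
\end{proposition}
\begin{proof}
Let $h$ range over the powers of two above a large constant $h_0$. Let $\mathcal P_h$ be the penalty \eqref{eq:penalty} with $\alpha=10^5$, $\tau=0$, and $y=h^{-90}/D$, so that $\mathcal P_{2h}\le\mathcal P_h\le(1+\alpha)\|\cdot\|^2$. Define
\[
 \pi_h:=\sup_m\ \mathbb P\bigl(\Psi_{20+6/h}(u)>e^h\bar m\text{ for some }u\in\mathbb C^m\text{ with }\mathcal P_h(u)\le1\bigr).
\]
By Proposition~\ref{prop:small}, $\pi_{h_1}\le1/n$ for some $h_1\lesssim\log\ell$. It suffices to prove that
\begin{equation}\label{eq:induction}
 \pi_h\le\pi_{2h}+1/h\qquad\text{if }h_0\le h<h_1\text{ and }\pi_{2h}\le1/2,
\end{equation}
since then $\pi_{h_0}\le1/2$, and the proposition follows by scaling.

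Fix $h$ and $m$. Let $\psi$ have parameters $(20+5/h,\,1/h,\,3h)$, so that $\sigma=1/(3h^2)$, and put
\[
 s=h^{15}D,\qquad j_*=h^{80},\qquad\Delta=h^{-100},\qquad y_*=\Delta^{110}/D .
\]
We expose $j_*$ independent blocks of $m$ points. Let $Z_j$ be the maximum of $\Phi(u)$ over all $u\in\mathbb C^{jm}$ that satisfy $\mathcal P_h(u)\le1$ and have at most $js$ nonzero entries outside the first block. We shall show that a large value of $Z_j$ is likely to grow when a block is added, and that it cannot keep growing.

\smallskip\noindent\emph{Step 1: the good event.} Consider numbers $y=2^{-k}y_*\ge n^{-5}$ with $k\ge0$, and powers of two $R\ge e^h\bar m$. A \emph{$y$-vector} is a vector $u'$ with entries in $\Delta^2\sqrt y\,\mathbb Z[\ii]$, whose support $T$ has size $t\le1/y$, and for which $(x_i)_{i\in T}$ is regular for the datum
\[
 (u',\psi,R,M),\qquad M=\Delta^{-100}(yt)^{-1/2}.
\]
Let $g'$ and $H'$ denote the gradient and Hessian at $u'$, evaluated on all sample points. Let $\Theta(u')$ be the expected operator norm of $\sum\psi''(U'_\xi)E_\xi\otimes E_\xi$ when the weights $\psi''(U'_\xi)$ are held fixed and the $E_\xi$ are formed from $m$ new points.

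Let $\mathcal G_j$ be the event that the first $jm$ points have the following properties.
\begin{enumerate}
\item[(a)] $\Psi_{20+3/h}(u)\le e^{2h}j_*\bar m$ whenever $\mathcal P_h(u)\le1$. Also \eqref{eq:H} and the conclusion of Proposition~\ref{prop:small} hold, with absolute constants and with $j_*\bar m$ in place of $\bar m$.
\item[(b)] Every $y$-vector with $yt\ge\Delta^4$ has defect at least $cth/\ell$.
\item[(c)] Every $y$-vector with defect at most $h^3t/\ell$ satisfies
\begin{align}
 \sum_{i\le m,\ i\notin T}\min\bigl\{|g'_i|^2,\ h^2R^2\Delta^2y\bigr\}&\le R^2\Delta/h,\label{eq:c1}\\
 \sum_{i\le m,\ i\notin T}\min\Bigl\{\Bigl|\sum_\xi c_\xi E_{\xi,i}\Bigr|^2,\ hR\Delta y\Bigr\}&\le2\Theta(u')+R/h\label{eq:c2}
\end{align}
for all real $c$ with $\sum c_\xi^2/\psi''(U'_\xi)\le1$, where $c_\xi=0$ if $\psi''(U'_\xi)=0$.
\end{enumerate}
These events decrease with $j$, and we claim that $\mathbb P(\mathcal G_{j_*}^c)\le\pi_{2h}+C/n$. For (a), use the definition of $\pi_{2h}$, Lemma~\ref{lem:flat}, and Proposition~\ref{prop:small}.

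For given $y,R,t$, Proposition~\ref{prop:count} bounds the expected number of $y$-vectors with defect at most $N$ by $M^{Ct}(j_*e^{-h})^te^{CN\ell}$. In (b) we have $M\le h^C$, so (b) follows from a union bound. In (c) we have $t\log M\lesssim(\log h)/y$, so for each $y$ the expected number of vectors concerned is at most $\exp(h^4/y)$. Given the points in $T$, the remaining points are independent. The left side of \eqref{eq:c1} then has mean at most $(m/D)\sum\psi'(U'_\xi)^2\lesssim e^{-h}R^2$. The supremum over $c$ of the left side of \eqref{eq:c2} has mean at most $\Theta(u')$. Applying \eqref{eq:conc} with failure probability $\exp(-2h^4/y)$, and noting that $1/y\ge\ell$, proves the claim.

In Steps 2--5 we show that, for $j<j_*$,
\begin{equation}\label{eq:growth}
 \mathbb P\bigl(Z_{j+1}\ge(1+h^{-71})Z_j\ \big|\ x_1,\ldots,x_{jm}\bigr)\ge\tfrac12\qquad\text{on }\mathcal G_j\cap\{Z_j\ge e^h\bar m\}.
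\end{equation}
This implies \eqref{eq:induction}. Indeed, suppose that $\mathcal G_{j_*}$ holds and $Z_1\ge e^h\bar m$. Outside an event of probability $e^{-cj_*}$, the growth in \eqref{eq:growth} then occurs at least $j_*/4$ times. This contradicts the bound $Z_{j_*}\le e^{2h}j_*\bar m$ from (a).

\smallskip\noindent\emph{Step 2: perturbing the maximizer.} Let $u$ attain $Z_j$, with $R\ge Z_j$ and $\lambda_0$ as in \eqref{eq:lagrange}. Then $R\le\lambda_0\le(1+\alpha)R$. Put $\lambda=(1+\alpha)\lambda_0$, so that $g_i=\lambda u_i$ on the light part of the support. By (a), every vector with $\mathcal P_h\le1$ satisfies the second condition in \eqref{eq:controlled}. In particular, $u$ is controlled by $R$.

Testing \eqref{eq:H} on sign patterns shows that, for any $v$, we have $|V_\xi|\le C\sqrt h\|v\|$ for all but $j_*\bar m\le e^{-h/2}R$ frequencies. Suppose that $\|u-u'\|^2\le h\Delta$. Then $|U_\xi-U'_\xi|\le h^{-48}$ outside an exceptional set of this size. From \eqref{eq:weights} and \eqref{eq:H} we obtain
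\begin{equation}\label{eq:perturb}
\begin{gathered}
 \sum_\xi|\psi'(U_\xi)-\psi'(U'_\xi)|+\sum_\xi|\psi''(U_\xi)-\psi''(U'_\xi)|\le h^{-40}R,\\
 \|g-g'\|\le R/h,\qquad R/2\le\ip{u'}{g'}\le2R .
\end{gathered}
\end{equation}
Let $c_\xi=\psi''(U'_\xi)(U_\xi-U'_\xi)$ outside the exceptional set, and $c_\xi=0$ on it. The sequence $\psi'(U_\xi)-\psi'(U'_\xi)-c_\xi$ is bounded by one and has $\ell^1$ norm $O(h^{-92}R)$. By \eqref{eq:H} and the monotonicity of $\psi'$,
\begin{equation}\label{eq:linearize}
 \Bigl\|g-g'-\sum_\xi c_\xi E_\xi\Bigr\|^2\le\frac{R^2\Delta}h,\qquad
 \sum_\xi\frac{c_\xi^2}{\psi''(U'_\xi)}\le\ip{g-g'}{u-u'}+R\Delta .
\end{equation}

We shall use the following criterion twice. Suppose that a unit vector $v$ is supported on at most $s$ indices which are light for $u$, possibly in the next block, and that $\ip v{H'v}\ge3\lambda_0$. Since $V_\xi^2\le h^{15}$, \eqref{eq:perturb} gives $\ip v{Hv}\ge2\lambda_0$. Lemma~\ref{lem:exchange}, with $\kappa=1$ and $S=3h^{17}$, then shows that
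\begin{equation}\label{eq:criterion}
 \text{some vector on }\supp u\cup\supp v\text{ has }\mathcal P_h\le1\text{ and }\Phi\ge(1+h^{-71})Z_j .
\end{equation}

\smallskip\noindent\emph{Step 3: pruning.} Let $\mu(y)=\sum_{i:\,|u_i|^2\le y}|u_i|^2$. Suppose first that $\mu(y_*)\le\Delta$. Deleting the entries counted by $\mu(y_*)$ leaves a vector $u'$ with at most $h^CD$ nonzero entries. Since $U\psi'(U)\le2(U-10)_+$, \eqref{eq:perturb} gives $\Psi_{10}(u')\ge R/4$. This contradicts the bound $(C\log h)^Cj_*\bar m$ from (a). Hence $\mu(y_*)>\Delta$.

Now let $y$ be one of the numbers from Step 1, with $\mu(y)\le\Delta$. We \emph{prune $u$ at $y$} as follows. Delete the entries with $|u_i|^2\le y$, and round the real and imaginary parts of the others towards zero to multiples of $\Delta^2\sqrt y$. Then, as long as the current vector $u'$ has an index in its support with $\ip{u'_i}{g'_i}<\frac18\lambda_0\omega_i|u_i|^2$, delete that entry. If $z$ is the restriction of $u$ to the deleted indices, then throughout the process
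\begin{equation}\label{eq:deleted}
 \lambda_0\|z\|_\omega^2\le8\lambda\bigl(\mu(y)+2\Delta^2\bigr).
\end{equation}

This is clear initially. Since $|u_i|^2\le|g_i|^2/\lambda_0^2\le1/D\le\Delta$, after one more deletion we still have $\|u-u'\|^2\le h\Delta$, so \eqref{eq:perturb} applies. By \eqref{eq:concave}, the vector $(1+\|z\|_\omega^2/(2\|u\|_\omega^2))u'$ is feasible. Maximality of $u$ and convexity give the first inequality below, and convexity applied to each operation gives the second:
\begin{equation}\label{eq:loss}
 \tfrac14\lambda_0\|z\|_\omega^2\le\Phi(u)-\Phi(u')\le\lambda\bigl(\mu(y)+2\Delta^2\bigr)+\tfrac18\lambda_0\|z\|_\omega^2 .
\end{equation}
This restores \eqref{eq:deleted}.

By \eqref{eq:perturb} and (a), the final vector $u'$ is controlled by $R$ and is a $y$-vector; here $t\ge D$ because $\ip{u'}{g'}>0$. It satisfies
\begin{equation}\label{eq:peaks}
 \ip{u'_i}{g'_i}\ge\tfrac18\lambda_0\omega_i|u'_i|^2\qquad(i\in\supp u'),
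\end{equation}
so its defect is at most $h^3t/\ell$ by Lemma~\ref{lem:trace}. Finally, $u'-z$ is feasible, so $-\ip{g'}z\le\Phi(u)-\Phi(u')$. We also have $\ip gz=\lambda_0\|z\|_\omega^2$ and $\|u-u'-z\|\le2\Delta^2$. With \eqref{eq:deleted} and \eqref{eq:loss}, these give
\begin{equation}\label{eq:bregman}
 \ip{g-g'}{u-u'}\le11\lambda\Delta .
\end{equation}

\smallskip\noindent\emph{Step 4: the small entries carry substantial mass.} Choose $y=2^{-k}y_*$ with $k\ge1$ and $\mu(y)\le\Delta<\mu(2y)$, and let $y'=\Delta^2y$. Since $2yj_*m>\Delta$, we have $y'\ge n^{-5}$. We claim that
\begin{equation}\label{eq:tail}
 \mu(y')>\Delta/20 .
\end{equation}
Otherwise, prune at $y'$. By \eqref{eq:deleted}, at most $\Delta/2$ of the mass on light indices is deleted, so the remaining support has size $t\ge\Delta/(4y)$. Hence
\[
 y't\ge\Delta^3/4,\qquad K\ge\Delta^{-100},\qquad|u'_i|\ge\Delta^2t^{-1/2}\ \text{ on the support}.
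\]
By (b) the defect is at least $cth/\ell$. Apply Lemma~\ref{lem:cell} with $\kappa=\Delta^2$ and with $\lambda/8$ in place of $\lambda$. Its hypothesis on the gradient follows from \eqref{eq:peaks}, because the indices of $T_1$ are light for $u$. We obtain a unit vector $v$ on at most $C\ell/h\le s$ light indices of $\supp u$, with $\ip v{H'v}\ge\lambda/9$. Then \eqref{eq:criterion} contradicts the definition of $Z_j$. This proves \eqref{eq:tail}.

\smallskip\noindent\emph{Step 5: a sparse vector in the next block.} Now let $u'$ be obtained by pruning at $y$. Indices outside the first block contribute at most $j_*sy'\le\Delta^2$ to $\mu(y')$. Every other index contributing to $\mu(y')$ lies outside $\supp u'$ and satisfies $\lambda^2|u_i|^2=\min\{|g_i|^2,\lambda^2y'\}$.

Split $g$ into $g'$, the sum $\sum c_\xi E_\xi$, and the error in \eqref{eq:linearize}. By \eqref{eq:bregman}, $\sum c_\xi^2/\psi''(U'_\xi)\le12\lambda\Delta$. Since $\lambda\le hR$, we can apply \eqref{eq:c1} to the first part and \eqref{eq:c2}, after scaling, to the second. We get
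\[
 \lambda^2\Delta/21\le72\lambda\Delta\,\Theta(u')+C\lambda R\Delta/h ,
\]
and hence $\Theta(u')\ge\lambda/2000\ge50\lambda_0$.

Apply Lemma~\ref{lem:gram} to the next block, with $\nu_\xi=\sigma\psi''(U'_\xi)/(C_0R)$ and $\gamma=h^{-3}$. Its hypotheses hold because $m\le e^{-h}R\ell$ and $h\lesssim\log\ell$. For $v$ supported on this block,
\[
 \ip v{H'v}+\ip{\ii v}{H'(\ii v)}=\frac{C_0R}{\sigma D}\,v^*Gv .
\]
So, with conditional probability at least $1/2$, there is a unit vector $v$ on at most $s$ new indices with $\ip v{H'v}\ge\Theta(u')/4-CR/h\ge3\lambda_0$. Now \eqref{eq:criterion} gives \eqref{eq:growth}.
\end{proof}

\subsection{Completion of the proofs}

It remains to pass from flat coefficients to the whole class \eqref{eq:Kr}, and from the torus to the cyclic group.

\begin{proof}[Proof of Theorem~\ref{thm:torus}]
Write $\mathcal V_r(m)$ for the left side of \eqref{eq:upper}. For the given $\Gamma$, let $A\ge1$ be the least number such that $\mathcal V_r(m)\le A(m+r\ell)$ for all $m$ and $r$; clearly $A\le n$. Proposition~\ref{prop:twosided} with $m_0=\lceil r\ell\rceil$ gives
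\begin{equation}\label{eq:bootstrap}
 \mathcal V_r(m)\le2m+CAr\ell\log\frac{2m}{m_0}\lesssim m+A^2r\ell
\end{equation}
when $r\ge1$ and $m\ge m_0$. The final bound in \eqref{eq:bootstrap} is trivial in the remaining cases.

Split $f\in\mathcal K_r$ according to the size of its coefficients. Those exceeding $A/\sqrt r$ form an element of $\mathcal K_{r/A^2}$, to which we apply \eqref{eq:bootstrap}. Those not exceeding $1/\sqrt r$ form an element of $\mathcal K_r^\flat$, where we may assume that $r\ge1$. The others split dyadically into $O(\log2A)$ polynomials, each in $2\mathcal K_s^\flat$ for some $s=4^{-k}r\ge1$. By Proposition~\ref{prop:dual} and Lemma~\ref{lem:flat} with $h=1$, each of the flat classes has $\mathcal V(m)\lesssim m+r\ell$. The triangle inequality now gives $\sqrt A\lesssim\log2A$. Thus $A\lesssim1$, which is \eqref{eq:upper}.

Apply Proposition~\ref{prop:twosided} again with $m_0=\lceil r\ell\rceil$ and with $\varepsilon/8$ in place of $\varepsilon$. Under \eqref{eq:count}, the supremum in \eqref{eq:torus} has mean at most $\varepsilon/4$. Since $|f|^2\le r$ and $\int|f|^4\le r$ on $\mathcal K_r$, the last inequality in \eqref{eq:conc} gives the probability bound.
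\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Take $d=1$ and $\Gamma=\{0,\ldots,n-1\}$. The points $x'_i=\lfloor nx_i\rfloor/n$ are independent and uniform on $n^{-1}\mathbb Z/\mathbb Z$, and
\[
 f(x'_i)=\sum_{k\ge0}\frac{(x'_i-x_i)^k}{k!}f^{(k)}(x_i).
\]
We have $|x'_i-x_i|\le1/n$, and $(2\pi n)^{-k}f^{(k)}\in\mathcal K_r$ whenever $f\in\mathcal K_r$. So \eqref{eq:upper} holds for the points $x'_i$, with $C$ multiplied by $e^{4\pi}$. Proposition~\ref{prop:twosided} and \eqref{eq:conc} apply on any probability space, so the last paragraph of the preceding proof gives \eqref{eq:energy} for independent draws.

Let $Z$ be the largest relative error in \eqref{eq:energy}. It is a convex function of the empirical measure, and $Z\le r$. By Hoeffding's comparison theorem \cite[\S6]{Hoeffding}, which holds for vector-valued sums, sampling without replacement does not increase $\E(Z-\varepsilon/2)_+$. For a uniform $m$-element subset we therefore have
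\[
 \mathbb P(Z>\varepsilon)\le2r\varepsilon^{-1}\exp(-c\varepsilon^2m/r),
\]
and \eqref{eq:count} allows the prefactor to be absorbed. In the Bernoulli model, $\bigl||S|-m\bigr|\le\varepsilon m/3$ except with probability $2e^{-c\varepsilon^2m}$. We condition on $|S|$ and apply the previous case with $\varepsilon/3$.
\end{proof}

\section{Complements}\label{sec:comp}

\subsection{Recovery}

RIP of order $3s$ with constant $1/8$ implies the error bound in Corollary~\ref{cor:recovery}. This is the deterministic argument of \cite{CRT}, in the form given in \cite[\S5.5]{BIK}. The corollary thus follows from Theorem~\ref{thm:main} with $r=3s$.

The deduction in \cite[\S4.2]{BIK} applies in the same way to signals that are not sparse. If $f$ has Fourier ratio at most $R$, then Fourier $\ell^1$ minimization recovers it from noiseless samples with relative error at most $\tau$, once \eqref{eq:energy} holds with $r\ge4R^2/\tau^2$. Hence $O(R^2\tau^{-2}\log n)$ random samples suffice simultaneously for all such $f$.

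\subsection{Optimality of the row count}

For independent draws, the order $r\log n$ is necessary for every integer $2\le r\le n$, already for RIP with constant $1/4$ and success probability $1/2$; compare \cite{BLM}. Any matrix with this property has $m\gtrsim r\log(en/r)$ rows \cite[Chapter 10]{FR}, which settles the case $r\le\sqrt n$.

For larger $r$, choose at least $r$ disjoint intervals in $\mathbb Z_n$, each with $\max\{1,\lfloor n/10r\rfloor\}$ elements. If $r\le m\le cr\log r$, each interval receives at least $10m/r$ sample points with probability at least $e^{-Cm/r}\ge r^{-1/2}$. The counts are negatively associated, so some interval does so with probability tending to one. A translate of $r^{-1/2}\sum_{0\le\xi<r}e(\xi x/n)$ has squared modulus at least $r/2$ on that interval, and it violates the upper bound in \eqref{eq:energy}.

We have not optimized the dependence on the distortion. One expects $\varepsilon^{-2}$ in place of $\varepsilon^{-4}\log(2/\varepsilon)$ in \eqref{eq:count}. The distortion enters our proof only through Proposition~\ref{prop:twosided} and the concentration inequality, since the upper estimate \eqref{eq:upper} does not involve it.

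\end{document}
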